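\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}\newcommand{\cX}{\mathcal X}\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\MA}{MA}

\title[Calabi-Yau threefolds of bounded height]{Calabi-Yau threefolds of bounded height and the movable cone theorem via Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

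\begin{document}
\begin{abstract}
We prove that the Calabi-Yau threefolds over $\overline\Q$ of bounded Faltings height belong to finitely many deformation families. No bound on a polarization or on the topology is assumed. This follows from a reduction theorem for the cone of big divisors, uniform in the height, which also gives the Kawamata-Morrison cone conjecture for all Calabi-Yau threefolds.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Two finiteness conjectures}
A \textbf{Calabi-Yau threefold} is a simply connected complex projective manifold $X$ of dimension $3$ with trivial canonical bundle. Then $H^1(\cO_X)=H^2(\cO_X)=0$, the cotangent bundle $\Omega_X$ is stable, and all minimal models of $X$ are smooth \cite{Ko}.

The Kawamata-Morrison conjecture \cite{Ka,Mo} predicts that $\Bir(X)$ has a rational polyhedral fundamental domain on the movable effective cone $\mathcal M^e(X)$. Cantat and Oguiso proved it for generic Wehler varieties, whose movable cone is the Tits cone of a universal Coxeter group \cite{CO}. A conjecture of Yau predicts that Calabi-Yau threefolds have finitely many deformation types. Both conjectures ask for divisors of bounded degree. We obtain such divisors from arithmetic.

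\subsection{Heights}
Let $X$ be defined over $\overline\Q$. A \textbf{weak model} of $X$ is a smooth scheme $\cX$, surjective and of finite type over the integers of a field of definition $K$, whose generic fiber is birational to $X$. The forms $\Omega\in H^0(X_K,K_X)$ which are regular on $\cX$ make up an invertible $\cO_K$-module, with norms $\|\Omega\|_\sigma^2=\int_{X^\sigma}|\Omega\wedge\overline\Omega|$. Let $h(\cX)$ be its arithmetic degree divided by $[K:\Q]$. The \textbf{height} of $X$ is the birational invariant
\[h(X)=\inf_{\cX}h(\cX).\]
It is at most the Faltings height computed on any smooth or semistable proper model.

\subsection{Main results}
\begin{theorem}\label{yau}
For every real number $h$, the Calabi-Yau threefolds over $\overline\Q$ with $h(X)\le h$ have finitely many deformation types. In particular, only finitely many rigid Calabi-Yau threefolds have height at most $h$.
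\end{theorem}

\begin{theorem}\label{cone}
Let $X$ be a Calabi-Yau threefold. Then
\begin{enumerate}
\item $\Bir(X)$ has a rational polyhedral fundamental domain on $\mathcal M^e(X)$;
\item $X$ has finitely many minimal models up to isomorphism;
\item $\Aut(X)$ has a rational polyhedral fundamental domain on the nef effective cone.
\end{enumerate}
\end{theorem}

Say that a big integral class $D$ is \textbf{minimal} if $D-E$ is not big for any pseudo-effective integral class $E\neq0$. Both theorems follow from the next one.

\begin{theorem}\label{main}
The minimal classes of a Calabi-Yau threefold $X$ have bounded volume. If $X$ is defined over $\overline\Q$ and $h(X)\le h$, the bound depends only on $h$.
\end{theorem}

The bound is not effective. We do not treat higher dimensions, nor Yau's conjecture without a bound on the height.

\subsection{Earlier work}
Boundedness is known for fibered Calabi-Yau threefolds \cite{Gr,EFGMS}, and in the presence of a big divisor of bounded volume \cite{Bi}. F.~Xu proved the cone conjecture and boundedness for rationally connected klt Calabi-Yau pairs, unconditionally in dimension $3$ \cite{Xu}. The report \cite[\S 6]{JS} mentions a proposed proof, by Li, of the cone conjecture in dimension three. We have not seen it, and we claim no priority for Theorem~\ref{cone}. To our knowledge, Theorem~\ref{yau} and the uniformity in Theorem~\ref{main} are new. Unlike the cone conjecture, they are non-trivial already for Picard number one.

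We use two recent preprints: the finiteness theorem of Dai and Liu (Theorem~\ref{dl}), and the semiampleness of nef divisors \cite{OA}. The latter is not needed for Theorem~\ref{main}, nor for Theorem~\ref{yau} up to flops.

\subsection{Strategy}
A minimal class of large volume gives an ample $\Q$-class $\alpha$ of volume about $1$, compared to which all effective divisors are huge. This forces the Seshadri constants of $\alpha$ to be bounded below, except along a few rational curves that can be resolved uniformly (Sections \ref{jets} to \ref{resol}). Taking Wronskians then becomes an operation that can be repeated indefinitely. If the Ricci-flat metric had large diameter, the repetition would violate the product formula (Section~\ref{arith}).

The differentiation arguments follow ideas of Ein, K\"uchle and Lazarsfeld \cite{EKL}, Demailly, Nakamaye, Hwang--Keum and Ambro--Ito. The comparison in \S\ref{genus} between general points of a bundle over $X\times X$ and points over the diagonal adapts an idea that we recall from OpenAI's work on abundance. Section~\ref{resol} is related to contraction criteria of Laufer and Jim\'enez. Proposition~\ref{diam} is an analogue of the matrix lemma of Masser and Bost for abelian varieties.

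\section{Minimal classes and the movable cone}
In this section we deduce Theorems \ref{yau} and \ref{cone} from Theorem~\ref{main}. We write $\beta\le\alpha$ when $\alpha-\beta$ is pseudo-effective, and $P(L)$ for the positive part of the divisorial Zariski decomposition of $L$.

\begin{lemma}\label{denom}
There is an integer $p=p(X)>0$ such that $pP(L)$ is integral for every pseudo-effective integral class $L$. Every such $L$ is $\Q$-effective.
\end{lemma}
\begin{proof}
Let $f\colon X'\to\overline X$ be a birational morphism from a minimal model onto a $\Q$-factorial variety, with exceptional primes $E_j$. The $E_j$-minimal model program over $\overline X$ provides an integral class $\ell_j$ of contracted curves covering $E_j$, with $-6\le E_j\cdot\ell_j<0$ and $E_k\cdot\ell_j\ge0$ for $k\ne j$. An effective $f$-anti-ample exceptional divisor is negative on all $\ell_j$. So $(-E_k\cdot\ell_j)$ is a non-singular $M$-matrix, and its determinant is at most $6^{\rho(X)}$. This bounds the denominators of pull-backs of Weil divisors.

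Run the $L$-minimal model program with scaling of an ample class $A$ \cite{BCHM}. The coefficients of the negative part of $L+tA$ are convex piecewise affine functions of $t>0$. The values at $0$ of their affine pieces have bounded denominators, and converge to the coefficients of $L-P(L)$. This proves the first assertion.

We may now suppose $L=P(L)$. The program then consists of flops between smooth models $X_k$. Each flop strictly decreases the integer $c_2(X_k)\cdot L$, as one sees by deforming it locally to flops of $(-1,-1)$-curves \cite{Fr}. These integers are the values at $0$ of the affine pieces of the function $t\mapsto c_2(X_k)\cdot(L+tA)$, which is therefore concave. It is non-negative by Miyaoka's inequality, so the integers are non-negative, and $L$ becomes nef. Finally, a nef divisor on a Calabi-Yau manifold is semiample \cite{OA}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
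Let $D$ be minimal. The class $pP(D)$ is integral, nef and big on a minimal model $X'$, and has bounded volume. The pairs $(X',pP(D))$ form a bounded family \cite[Corollary 1.6]{Bi}. There are finitely many minimal models with a polarization of bounded degree, up to polarized isomorphism \cite[Corollaries 4.4 and 4.5]{Sz}. Hence the classes $P(D)$ lie in finitely many $\Bir(X)$-orbits. The divisor $D-P(D)$ is supported on the finitely many primes contracted by $P(D)$, and its coefficients are less than $1$ by minimality. So there are finitely many orbits of minimal classes.

Every extreme point of the convex hull of the big integral classes is minimal. By Looijenga \cite[4.1 and 4.14]{Lo}, finiteness of the orbits of extreme points gives a rational polyhedral fundamental domain on the cone spanned by the rational pseudo-effective classes. By Lemma~\ref{denom}, this is the effective cone. In dimension $3$, this implies the three assertions \cite{GLSW}.
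\end{proof}

\begin{proof}[Proof of Theorem~\ref{yau}]
The ample models of the minimal classes form a bounded family \cite{Bi}. Taking $\Q$-factorial terminalizations over a stratification, we see that each $X$ is birational to a member of one of finitely many families of Calabi-Yau threefolds. Flops deform \cite{KM}, so $X$ deforms to a minimal model of a very general deformation of this member. Up to $\Aut(\C)$ there are finitely many such very general threefolds, and each has finitely many minimal models. The conjugates of these models have finitely many deformation types.
\end{proof}

A \textbf{sparse sequence} is a sequence of Calabi-Yau threefolds $X_i$, with ample $\Q$-classes $\alpha_i$ and numbers $N_i\to\infty$, such that $1\le\alpha_i^3\le2$ and
\[\text{no integral class $E\ne0$ satisfies }0\le E\le N_i\alpha_i.\]
Minimal classes $D_i$ with volumes $v_i\to\infty$ give such a sequence. Take $N_i=v_i^{1/3}/2$, and $\alpha_i$ close to $(3/2v_i)^{1/3}P(D_i)$ on a minimal model where $P(D_i)$ is nef. Thus Theorem~\ref{main} reduces to the following statement.

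\begin{theorem}\label{nosparse}
There is no sparse sequence whose members have bounded height, or are all birational to one threefold.
\end{theorem}

In Sections \ref{jets} to \ref{resol} we fix a sparse sequence, drop the index $i$, and take $i$ large. The letters $c$ and $C$ denote positive constants independent of $i$. For given $i$, the integers $m$ are large and divisible. Note that
\begin{equation}\label{coef}
\text{an effective $\Q$-divisor of class $\alpha$ has coefficients less than $1/N$.}
\end{equation}

\section{Jets}\label{jets}

\subsection{Initial forms}
Let $(V_m)$ be a graded linear series on a smooth variety of dimension $n$. Let $T$ be the tangent space at a very general point, and $G_m\subset\C[T]$ the span of the initial forms of the elements of $V_m$. Then $\dim G_m=\dim V_m$ and $G_mG_{m'}\subset G_{m+m'}$. Differentiating with respect to the point shows that $G_m$ is stable under the derivations $\partial_v$, $v\in T$. Put
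\[a(v)=\sup\{k/m\mid\partial_v^kG_m\ne0\},\qquad w=\sup_va(v).\]
Thus $w$ is the supremum of the vanishing orders divided by $m$. Clearly $a(v+v')\le a(v)+a(v')$, and for $v\neq0$
\begin{equation}\label{box}
\dim V_m\le(a(v)m+1)(wm+1)^{n-1}.
\end{equation}

\begin{lemma}\label{forms}
Let $t$ be rational, and suppose $a(v)>t$ for all $v\ne0$ in a subspace $T'$. Then some $G_m$ contains forms of degree $tm$ with no common zero in $\mathbb P(T')$. If the series is birational and $t'<t$, then $G_m|_{T'}$ contains all forms of degree at most $t'm$.
\end{lemma}
\begin{proof}
For each $v$, differentiation gives a form of degree $tm$ in some $G_m$ that does not vanish at $v$. Powers of finitely many of these forms prove the first assertion. The ring $\C[T']$ is a finite module over the ring they generate. If the series is birational, some $G_{m'}$ contains generators of this module.
\end{proof}

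We apply this in two situations. In the first, $\cW=M=X$ and $\beta=\alpha$. In the second, $M=X\times X$, $\beta$ is the sum of the two pull-backs of $\alpha$, and $\cW$ is a $\mathbf G_a$-torsor over the complement of a subset of codimension $2$. In both, $V_m$ is an invariant space of sections of $m\beta$ on $\cW$, with $\dim V_{2m}\le C\dim V_m$ and $w\ge1$.

Let $\Omega'$ be the reflexive sheaf on $M$ of invariant $1$-forms on $\cW$. It is $\Omega_M$, or an extension of $\cO$ by $\Omega_M$. So it is semistable of slope $0$ for every movable curve class \cite{CP}. For such classes, maximal slopes add under tensor products \cite{GKP}.

\begin{lemma}\label{nogap}
For some $t\ge cw$, the span $U$ of $\{v\mid a(v)\le t\}$ is a proper subspace whose annihilator $U^\perp\subset\Omega'$ has numerically trivial determinant.
\end{lemma}
\begin{proof}
Fix a small constant $\eta$. There is $t\in[\eta^nw/2n,w/2n]$ such that $t$ and $\eta t$ give the same space $U$. It is proper and canonical, so it defines a saturated subsheaf $U^\perp\neq0$. Elements of $G_m$ have degree at most $n\eta tm$ along $U$.

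Let $\gamma$ be a movable class with $\beta\cdot\gamma=1$, and put $d=-\deg_\gamma U^\perp\ge0$. Let $Q=U^\perp/U_1^\perp$ be the last Harder-Narasimhan quotient. The maximal slopes of $U_1^\perp$, $Q$ and $\Omega'/U^\perp$ are at most $0$, $-d/n$ and $d$.

The bundle on $M$ associated with $V_m$ has degree $0$. Filter it by the vanishing order, then by the degrees of the initial form along $U_1$ and along $U$. The graded pieces embed in sheaves
\[S^p(U_1^\perp)\otimes S^qQ\otimes S^r(\Omega'/U^\perp)\otimes\cO(m\beta),\qquad r\le n\eta tm,\]
of maximal slope at most $m-(q+r)d/n+2rd$. Some $f\in G_{m/2}$ has degree at least $tm/2$ along $U_1$, and so does every non-zero element of $fG_{m/2}$. Hence $q+r\ge tm/2$ for a fixed fraction of the rank. Adding up the degrees gives
\[0\le1-ctd+2n\eta td,\]
with $c$ independent of $\eta$. So $d\le C/t\le C$. As $\gamma$ is arbitrary, $0\le-\det U^\perp\le C\beta$, and this class vanishes by sparseness.
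\end{proof}

Take $V_m=H^0(X,m\alpha)$. Since $\Omega_X$ is stable, $U=0$. By Lemma~\ref{forms}, $m\alpha$ generates jets of order $cwm$, so $(cw)^3\le2$. Thus, at a very general point $x$,
\begin{equation}\label{thick}
w\le C\quad\text{and}\quad\eps(\alpha,x)>\delta_0,
\end{equation}
where $\eps$ is the Seshadri constant and $\delta_0>0$ is a rational constant.

\subsection{Wronskians}
Let $L$ be a line bundle on a smooth threefold $Y$. For $j\geq 0$, put $r=\binom{j+3}3$ and $e=rj/4$. The \textbf{Wronskian} of order $j$ of $r$ sections is
\[W=\det\big(\partial^Is_a/I!\big)_{|I|\le j,\ a\le r}\in H^0(Y,rL+eK_Y).\]
It is non-zero at a point exactly when the $s_a$ span the $j$-jets there. If $s_a\in\mathfrak a^{\nu_a}$ for an ideal $\mathfrak a$, then
\begin{equation}\label{word}
W\in\mathfrak a^{\sum\nu_a-3e}.
\end{equation}
For the ideal of a smooth curve, $3e$ can be replaced by $2e$.

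We say that a $\Q$-divisor $D$ has \textbf{order} at least $\nu$ along $\mathfrak a$ if the equation of $mD$ lies in $\mathfrak a^{m\nu}$.

\begin{lemma}\label{diff}
Let $D\geq 0$ have class $\theta\alpha$, and suppose $2\mult_yD\le\delta<\eps(\alpha,y)$. There is $D'\geq 0$ of class $(1+\theta)\alpha$, not containing $y$, with the following property: wherever $D$ has order at least $\nu$ along an ideal, $D'$ has order at least $\nu/9-\delta$.
\end{lemma}
\begin{proof}
Let $j=\delta m$. The products of the equation of $mD$ with sections of $m\alpha$ give at least $r/9$ independent $j$-jets at $y$. Complete them to a basis with sections of $m(1+\theta)\alpha$, and put $D'=\operatorname{div}(W)/rm$.
\end{proof}

By \eqref{thick}, there is a non-zero Wronskian $W_0$ of order $j=\delta_0m$ of sections of $m\alpha$. Put $D_0=\operatorname{div}(W_0)/rm$. Its class is $\alpha$.

\begin{lemma}\label{special}
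There is a constant $c_0>0$ such that $\eps(\alpha,y)\le c_0$ implies $\mult_yD_0\ge c$. These points lie in a closed set $B$ of dimension at most $1$.
\end{lemma}
\begin{proof}
Put $\eta=c_0=\delta_0/400$ and $\eps=\eps(\alpha,y)$. Choose a curve $\Gamma$ with $\alpha\cdot\Gamma<2\eps\mult_y\Gamma$. We claim that every section $s$ of $m\alpha$ of order at least $j/2$ at $y$ has order at least $\eta m$ along $\Gamma$.

Suppose not. At a very general point of $\Gamma$ the Seshadri constant is at least $\eps$. Apply Lemma~\ref{diff} there, with $D=(\eps/4\eta m)\operatorname{div}(s)$ and $\delta=\eps/2$, after a small rational perturbation. We get $D'\not\supset\Gamma$ with $\mult_yD'\ge5\eps$. Then $2\alpha\cdot\Gamma\ge5\eps\mult_y\Gamma$, which is false.

So, in each degree at least $j/2$, the initial forms at $y$ vanish to order $\eta m$ along a tangent line of $\Gamma$. They span a subspace of codimension at least $(\eta m)^2/2$. For an adapted basis of any $r$-dimensional space of sections, the orders at $y$ therefore add up to at least $3e+cm^4$. We conclude by \eqref{word} and \eqref{coef}.
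\end{proof}

\begin{lemma}\label{nef}
On the normalization of a curve $\Gamma\not\subset B$, all subbundles of $T_X$ and $\Omega_X$ have degree at most $C\alpha\cdot\Gamma$. Consequently $c_2(X)\cdot\alpha\le C$.
\end{lemma}
\begin{proof}
Let $F\subset T_X$ be a subbundle; its annihilator $F^\perp$ has the same degree. Filter the jets by giving weight $2$ to $F^\perp$ and weight $1$ to $F^*$. The bundle of jets of $m\alpha$ of weight at most $k=c_0m$ is generically generated, so its slope is non-negative. The mean exponent of a variable of weight $1$ is about $k/4$, and that of a variable of weight $2$ is about $k/8$. So the slope is $m\alpha\cdot\Gamma-(k/8)\deg F+o(m)$, which proves the first assertion.

The $\Q$-twisted bundle $\Omega_X\langle C\alpha\rangle$ is then nef on a general surface in $|m\alpha|$. Its inequality $c_2\le c_1^2$ gives the second.
\end{proof}

\section{Curves of small degree}

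\subsection{Curves of positive genus}\label{genus}
\begin{proposition}\label{gap}
For every $l$ there is $c_l>0$ with the following property. If $Z\subset X$ is a subscheme of dimension $1$, with generic multiplicities at most $l$ and $H^1(\cO_Z)\neq0$, then $\alpha\cdot Z\ge c_l$.
\end{proposition}
\begin{proof}
Put $\tau=\alpha\cdot Z$; we may assume $\tau\le c_0$. Replacing $Z$ by the support scheme of a non-zero section of $\omega_Z$, we may assume that this section generates $\omega_Z$ generically. Serre's construction \cite{Ha} gives a reflexive sheaf
\[0\to\cO_X\to\cE\to I_Z\to0,\qquad c_1(\cE)=0,\quad c_2(\cE)=[Z],\]
and a non-trivial $\mathbf G_a$-torsor $A\to X\setminus Z$. The reflexive hull $\cE_k$ of $S^k\cE$ is the sheaf of functions on $A$ of degree at most $k$ in the fibers.

\smallskip\noindent\emph{Step 1. A section $s$ of $m\alpha$ on $A$ has degree $k\le Cm$ in the fibers.}
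Suppose $q=k/m\ge1$. Let $\cW=(A\times A)/\mathbf G_a$, with fiber coordinate $u=u_1-u_2$. The section $\sum_p(-1)^p\,s^{(p)}(u_1)\,s^{(k-p)}(u_2)$ descends to $\cW$ and has degree $k$ in $u$. From now on let $m$ vary, and let $V_m$ be the space of sections of $m\beta$ on $\cW$ of degree at most $qm$ in $u$. The $u$-derivatives of the powers of our section show that
\begin{equation}\label{dimV}
cqm^7\le\dim V_m\le Cqm^7.
\end{equation}

We first bound $w$ from above. The subseries of degree at most $m$ in $u$ has dimension at least $cm^7$. Its vanishing orders are at most $Cm$, by \eqref{thick} applied to leading coefficients. By \eqref{box} and Lemma~\ref{forms}, $G_m$ contains all forms of degree at most $cm$.

The extension $\Omega'$ does not split. Otherwise $A$ would have a connection, flat because $H^0(\Omega^2_X)=0$. As $X\setminus Z$ is simply connected, $\cE$ would split analytically, hence algebraically. By stability, the sheaf $U^\perp$ of Lemma~\ref{nogap} therefore contains one of the two summands of $\Omega_{X\times X}$. By symmetry it contains both, so $U$ is zero or vertical. Apply Lemma~\ref{forms} to a hyperplane $T'$ transverse to the vertical line, and multiply by powers of the equation of $T'$. This gives $\dim V_m\ge cw^6m^7$, hence
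\begin{equation}\label{upper}
w\le Cq^{1/6}.
\end{equation}

We now bound $w$ from below. We have $h^0(S^p\Omega_X\otimes\cO(2m\alpha))\le C(p+1)^2m^3$ for all $p$. To see this, filter by the powers of the ideal of a complete intersection curve, of class proportional to $\alpha^2$, on which $\Omega_X$ is semistable. The diagonal of $A\times A$ gives a copy $\Delta$ of $X\setminus Z$ in $\cW$, whose conormal bundle has graded pieces $\Omega_X$ and $\cO$. So vanishing to order $\nu$ along $\Delta$ imposes at most $C\nu^4m^3$ conditions. By \eqref{dimV}, half of a suitable basis of $V_m$ vanishes there to order $\nu=cq^{1/4}m$.

Let $x$ be very general, and $E$ the exceptional divisor of its blow-up. Take a very general complete intersection curve $\Gamma$ of class proportional to $(\alpha-\delta_0E)^2$, and map it to $\{x\}\times X$. It avoids $Z$, and at least $c\,\alpha\cdot\Gamma$ of its points map to $(x,x)$. On $\Gamma$, the degree $0$ bundle associated with $V_m$ injects into the bundle of jets of order $\lfloor wm\rfloor$. By Lemma~\ref{nef}, the saturation of the image has slope at most $Cwm\,\alpha\cdot\Gamma$. At each point over $(x,x)$, half of a basis has jets vanishing to order at least $\nu-wm$. Hence $\nu\le Cwm$, that is, $q^{1/4}\le Cw$. With \eqref{upper}, this gives $q\le C$.

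\smallskip\noindent\emph{Step 2. Riemann-Roch.}
Constants may now depend on $l$. By Lemma~\ref{special}, $D_0$ has order at least $c$ along $I_Z$ at the generic points of $Z$. Let $H\in|b\alpha|$ be a general very ample surface. By \eqref{coef}, Lemma~\ref{diff} applies to $D_0$, with $\delta=2/N$, at the general point of every curve in $H$. So $I_Z|_H\langle C\alpha\rangle$ is nef, and $\cE|_H\langle t_1\alpha\rangle$ is ample for some constant $t_1$.

For large $k$, it follows that $H^1(H,\cE_k(m'\alpha))=0$ for all $m'\ge m_1=t_1k$. Hence $H^2(X,\cE_k(m_1\alpha))=0$. Since $\cE_k$ is self-dual, $2\,\mathrm{ch}_3(\cE_k)$ is the length of $\mathcal Ext^1(\cE_k,\cO)$, so it is non-negative. Riemann-Roch gives, for $m=m_1$,
\[h^0(\cE_k(m\alpha))\ge(k+1)\Big(h^0(m\alpha)-\frac{k(k+2)}6\,\tau m_1\Big).\]
As $h^0(H,\cE_k(m'\alpha))\le(k+1)h^0(H,m'\alpha)$, the same inequality holds for all positive multiples $m\le m_1$ of $b$. Take $m=tk$, with $t$ a small constant. By Step 1 the left side is at most $(k/2+1)h^0(m\alpha)$. Letting $k\to\infty$ gives $t^3\le2t_1\tau$.
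\end{proof}

\subsection{Rational curves}
Call an integral curve \textbf{short} if its degree is less than $\min(c_0,c_2/2)$. By Proposition~\ref{gap}, a short curve is smooth and rational. Its conormal bundle has no quotient of degree $\le-2$, since this would define a double curve with $H^1(\cO)\ne0$. So the two degrees of the conormal bundle lie in $[-1,3]$.

\begin{lemma}\label{bog}
Let $\Gamma_1,\dots,\Gamma_k$ be disjoint short curves of total degree at most $1$. If an effective $\Q$-divisor of class $\alpha$ has multiplicity at least $q\ge c$ along each of them, then $kq\le C$.
\end{lemma}
\begin{proof}
Let $Y$ be the blow-up of these curves, with exceptional divisor $E=\sum E_a$. The bundle $\mathcal F=\Omega_Y(\log E)$ has determinant $2E$. Its discriminant $\mathsf d=6c_2-2c_1^2$ satisfies $\mathsf d\cdot\alpha\le C$ by Lemma~\ref{nef}, and
\[\mathsf d\cdot E_a=6c_2(E_a)-2K_{E_a}^2=8.\]
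By \eqref{coef} and Lemma~\ref{diff}, there is a linear system in $|2m\alpha|$ without fixed component and with multiplicities $mq_a\ge mq/10$. Resolve it by a modification of $Y$, and let $P$ be the sum of $\alpha$ and $1/m$ times its moving part. Then $P$ is nef, $P^3\ge1$, and $P\le3\alpha-\sum q_aE_a$, with equality after push-forward to $Y$.

Thus $\alpha\cdot P^2$ and $E\cdot P^2$ are bounded. Since $\mathcal F$ contains the pull-back of $\Omega_X$, Lemma~\ref{nef} bounds all its Harder-Narasimhan slopes with respect to $P^2$. Bogomolov's inequality, in the form
\[P^3\,(\mathsf d\cdot P)\ge-9(\mu_{\max}-\mu)(\mu-\mu_{\min})\]
of \cite[Theorem 5.1]{La}, gives $3\,\mathsf d\cdot\alpha-8\sum q_a\ge-C$.
\end{proof}

\begin{proposition}\label{Z}
Along a subsequence, there is a union $Z$ of a bounded number of short curves, with $\alpha\cdot Z\to0$, such that for every curve $\Gamma\not\subset Z$ with normalization $\widetilde\Gamma$, and every point $y$,
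\[\alpha\cdot\Gamma\ge c\mult_y\Gamma\quad\text{and}\quad\alpha\cdot\Gamma\ge c\operatorname{length}(\cO_{\widetilde\Gamma}/I_Z\cO_{\widetilde\Gamma}).\]
\end{proposition}
\begin{proof}
Take $k$ short curves of degrees less than $\min(1,c_1)/k$. Their union has $H^1(\cO)=0$. So it is a forest with at most three branches at each point, and a third of the curves are pairwise disjoint. By Lemmas \ref{special} and \ref{bog}, $k$ is bounded. Along a subsequence, a bounded number of curves thus have degrees tending to $0$, and all others have degree at least $c$. This defines $Z$.

Let $\mathfrak a$ be $I_Z$ or $\mathfrak m_y$, and fix a small $\lambda>0$. The sections of $m\alpha$ lying in $\mathfrak a^{\lambda m}$ have codimension at most $C\lambda^3m^3$. For $I_Z$, this follows from the bound on the conormal bundles and the inclusion $I_Z^{(2p)}\subset I_Z^p$.

Suppose that $\eps(\alpha,y')>\delta$ at a general point $y'$ of $\Gamma$. Vanishing to order $\lambda m/40$ along $\Gamma$ then imposes at least $c\delta\lambda^2m^3$ conditions. If $\lambda$ is a small multiple of $\delta$, some section in $\mathfrak a^{\lambda m}$ does not satisfy them. Lemma~\ref{diff} gives a divisor of class $2\alpha$, not containing $\Gamma$, of order at least $\lambda/20$ along $\mathfrak a$. Both inequalities follow, with $c$ depending on $\delta$.

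This settles the curves outside $B$. If $\Gamma\subset B$, all other curves through its general point $y'$ are outside $B$. So $\eps(\alpha,y')\ge c$, and the argument applies again.
\end{proof}

\section{A uniform resolution}\label{resol}
The goal of this section is the following result.

\begin{theorem}\label{uniform}
Along a subsequence, there are a constant $\delta>0$, smooth projective modifications $Y\to X$, and effective exceptional $\Q$-divisors $G$, such that $P=\alpha-G$ is ample and $\eps(P,y)>\delta$ for all $y\in Y$.
\end{theorem}

If $Z$ is empty, we take $Y=X$. Otherwise we treat one connected component at a time; we still call it $Z$, and write $I$ for its ideal.

For fixed $k$, the schemes $V(I^k)$ form a bounded family, and $H^1(\cO/I^k)=0$ by Proposition~\ref{gap}. Fix a non-principal ultrafilter on the indices. The ultraproducts of the $V(I^k)$ define a smooth formal threefold $\fX$ over the ultrapower $\mathbf k$ of $\C$, along a curve still denoted by $Z$. Statements of bounded complexity about a fixed $V(I^k)$ pass between $\fX$ and almost all $X_i$. The canonical bundle of $\fX$ is trivial, $H^1(\cO_\fX)=0$, and coherent sheaves have no $H^2$. Put $R=H^0(\cO_\fX)$.

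\subsection{Formal functions}
\begin{lemma}\label{fun}
For each component $\Gamma$ of $Z$, there are $g_1,g_2\in R$ with the same order along $\Gamma$ and linearly independent initial forms. Hence the dimension of $R/\{\ord_\Gamma\ge p\}$ grows at least quadratically in $p$.
\end{lemma}
\begin{proof}
It suffices to find such functions on $V(I^k)\subset X$ for each fixed $k$, with order bounded independently of $k$ and $i$. They will be quotients $s/s_H$ of global sections.

Let $Y$ be the blow-up of $\Gamma$, with exceptional divisor $E$. By Lemma~\ref{bog}, $\alpha-\lambda E$ is not big for $\lambda\ge C$. The formula $\alpha^3=3\int\operatorname{vol}_{Y|E}(\alpha-\lambda E)\,d\lambda$ of \cite{BFJ} gives a rational $\lambda\in[c,C]$ with restricted volume at least $c$. Let $y\in E$ be very general. Effective divisors of class $(\alpha-\lambda E)|_E$ have bounded multiplicities. So, by \eqref{box} and Lemma~\ref{forms}, the restriction to $E$ of some system $\mathcal L=|m(\alpha-\lambda E)|$ has a subsystem $\mathcal L_y$ whose base ideal at $y$ has integral closure $\mathfrak m_y^{\kappa m}$, with $\kappa$ a constant. Put $t_0=4/\kappa+1/\lambda\le C$.

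Let $H=\operatorname{div}(s_H)\in|l\alpha|$ be general, with $l$ large. At each point of $H\cap Z$, let $v$ be the monomial valuation with weight $l$ on $s_H$ and weight $1$ on two generators of $I$. Put $b=k+t_0+4$. The inequalities $v\ge bm'$ at these $l\,\alpha\cdot Z$ points impose about $(bm')^3(\alpha\cdot Z)/6$ conditions. Since $\alpha\cdot Z\to0$, for any constant $\eta\in(0,1)$ there is $D_2\geq 0$ of class $\eta\alpha$ with all $v(D_2)\ge b$. Write its pull-back as $a_2E+D_2'$. By Lemma~\ref{bog}, $a_2\le C\eta$. For small $\eta$, the divisor $D_2'|_E$ therefore has multiplicities less than $1$.

Choose $t\in[4/\kappa,t_0]$ such that $a=t\lambda+a_2$ is an integer. Let $D_1'$ be $t/m$ times an average of many general members of $\mathcal L$. Put
\[\Delta'=D_1'+D_2'+\Big(1-\frac{t+2}l\Big)H,\qquad L=H-aE.\]
Then $L-\Delta'\equiv(2-\eta)\alpha$ is nef and big.

The multiplier ideal $\cJ(\Delta'|_E)$ is trivial near $y$. If we replace $\mathcal L$ by $\mathcal L_y$, we get a smaller ideal, which has an isolated zero at $y$ and lies in $\mathfrak m_y^2$. The moving part of $\mathcal L_y$ is big. So, by Nadel's theorem, the sections of $(K_E+L)\otimes\cJ(\Delta'|_E)$ generate the $1$-jets at $y$.

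By the adjoint ideal sequence and Nadel's theorem on $Y$ \cite[\S 9.5]{Laz}, two independent sections extend to $K_Y+E+L$. They give sections $s_1,s_2$ of $\cO_X(H)$, of order $a-2\le C$ along $\Gamma$, with independent initial forms. They lie in the adjoint ideal, so for each valuation $v$ above, whose log discrepancy on $X$ is $l+2$,
\[v(s_p)\ge v(aE+\Delta')-(l+2)\ge b+(l-t-2)-(l+2)\ge k.\]
Thus $s_p\in(s_H)+I^k$, and $s_p/s_H$ is a function on $V(I^k)$.
\end{proof}

Let $J\subset\cO_\fX$ be the ideal generated by the elements of $R$ that vanish on $Z$.

\begin{lemma}\label{open}
The ideal $J$ contains a power of $I$.
\end{lemma}
\begin{proof}
Since $J$ is a quotient of a trivial bundle, $H^1(J)=0$ and $H^0(\cO/J)=\mathbf k$. By Lemma~\ref{fun}, $J\ne0$. If $V(J)$ has dimension $1$, a branch transverse to $Z$ would carry infinitely many independent functions, so we are done.

Suppose that $V(J)$ contains a formal surface. Sheaves of dimension $1$ have finite-dimensional $H^1$, so the divisorial part of $V(J)$ has $h^0(\cO)<\infty$. Choose a minimal non-zero effective divisor $\Theta\subset V(J)$ with $h^0(\cO_\Theta)<\infty$. By minimality, $\Theta\setminus Z$ is connected. For each prime component $S$, the sequence
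\[0\to\cO_S(S-\Theta)\to\cO_\Theta\to\cO_{\Theta-S}\to0\]
shows that
\begin{equation}\label{alt}
\text{either $\Theta=S$, or $h^1(\cO_S(S-\Theta))=\infty$.}
\end{equation}

Let $\widetilde S$ be the minimal resolution of the normalization of $S$, so that $K_{\widetilde S}+\Delta=S|_{\widetilde S}$ with $\Delta\ge0$. Let $Z_S$ be the preimage of $Z$; it is connected. If $Z_S$ were a point or negative definite, we would have $h^0(\cO_S)=\infty$, and $h^1<\infty$ for all line bundles on $S$. This contradicts \eqref{alt}. Since $H^1(\cO_S)=0$, we have $h^1(\cO_{\widetilde S})<\infty$, so no cycle on $Z_S$ has positive square. Hence there is an effective cycle $F$ with support $Z_S$ which is orthogonal to all its components.

We claim that $\Theta\cdot F\ge0$. Otherwise $K_{\widetilde S}\cdot F<0$, so $\widetilde S$ is ruled over a formal disk, and we may take $F$ to be a fiber. Then $\Delta\cdot F+(\Theta-S)\cdot F\le1$. The product of $\cO_S(S-\Theta)$ with the conductor ideal has degree at least $-1$ on the generic fiber. So $h^1(\cO_S(S-\Theta))<\infty$, and $\Theta=S$. If $\Delta\cdot F=0$, the conductor ideal has $h^0=\infty$. If $\Delta\cdot F=1$, it has $h^1<\infty$ and the conductor subscheme has $h^0=\infty$. In both cases $h^0(\cO_\Theta)=\infty$. This proves the claim.

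Let $g\in R\setminus\{0\}$, and let $b$ be the largest rational number with $\operatorname{div}(g)\ge b\Theta$. The difference does not contain some component $S$, and has degree at most $0$ on its cycle $F$. So it does not meet $S\setminus Z$. By connectedness, it does not meet $\Theta\setminus Z$.

Thus, if $g$ and $g'$ have the same order along a component $S$, then $u=g/g'$ is a unit on $\Theta\setminus Z$. Its divisor on each $\widetilde S$ is a multiple of $F$. Suppose that $u$ is not constant on $S$. Replacing $u$ by $1/u$, or subtracting a constant, we get a quotient of the same kind that vanishes on $Z_S$. By connectedness, it vanishes over $Z$ on every component. Its high powers are then regular on $\Theta$, which contradicts $h^0(\cO_\Theta)<\infty$.

So $R/\{\ord_S\ge p\}$ has dimension at most $p$. Since $S$ contains a component of $Z$, this contradicts Lemma~\ref{fun}.
\end{proof}

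\subsection{The contraction}
\begin{lemma}\label{milnor}
For almost all $i$, the curve $Z\subset X$ contracts analytically to an isolated hypersurface singularity with bounded Milnor number.
\end{lemma}
\begin{proof}
By Lemma~\ref{open}, $J$ comes from ideals on $X$, still denoted by $J$, that contain a fixed power of $I$. The sheaf $J/J^2$ is globally generated and $H^1(\cO/J)=0$. So all $H^1(J^p/J^{p+1})$ vanish, and generators lift to the completion of $X$ along $Z$. They define a proper formal morphism with fiber $V(J)$. Another fiber of positive dimension would give infinitely many curves of degree at most $\alpha\cdot V(J)\to0$, contrary to Proposition~\ref{Z}. By Artin's theorem \cite{Ar}, $Z$ is contractible. The contraction is small and crepant, so the singularity is an isolated compound Du Val point.

A neighborhood of $Z$ has a small deformation whose compact curves are $n$ disjoint $(-1,-1)$-curves \cite{Fr}. Comparing Euler characteristics shows that the Milnor number is at most $2n$. We bound $n$.

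By Proposition~\ref{Z}, $m\alpha$ generates jets of order $j=cm$ outside the curves of degree tending to $0$. Take three general linear combinations of Wronskians of order $j$. Near $Z$, they have no common zero outside $Z$. Their local intersection number along $Z$ is at most $(rm\alpha)^3$, because all local contributions of an ample class are non-negative \cite[\S 12.2]{Fu}.

The line bundle, its sections and the $3$-form extend to the deformation, since the obstruction groups vanish. So the Wronskians extend, and their local intersection number is unchanged. On each new curve $m\alpha$ has degree $m\tau$, with $\tau\le\alpha\cdot V(J)\to0$. The initial forms of degree $p$ along this curve form a space of dimension $(p+1)(p+1+m\tau)$. An adapted basis of $r\sim j^3/6$ sections thus has mean order at least $(\frac34\,2^{-1/3}-o(1))j$. By \eqref{word}, with $2e=rj/2$, each Wronskian vanishes to order at least $rj/12$ along the curve. Blowing it up shows that the curve contributes at least $2(rj/12)^3$. Hence $n\le C$.
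\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
The ring $R$ is the limit of the completed local rings of these singularities. By Lemma~\ref{milnor}, it is an isolated hypersurface singularity, and $\fX$ is the completion of a small resolution of it. Choose an ideal of $R$ of finite colength whose blow-up is smooth and dominates this resolution. Its extension to $\fX$ comes from ideals $\mathfrak b\supset I^k$ on $X$, with $k$ fixed.

Blow up these ideals for all connected components. For almost all $i$ we get a smooth threefold $Y$, with exceptional divisor $G_0$, such that a fixed multiple of $-G_0$ is very ample on $G_0$. Put $P=\alpha-\lambda G_0$, with $\lambda$ a small constant. For a curve $\Gamma\subset G_0$, we have $P\cdot\Gamma\ge c\mult_y\Gamma$. For any other curve, Proposition~\ref{Z} gives $P\cdot\Gamma\ge\frac12\alpha\cdot\Gamma\ge c\mult_y\Gamma$. We conclude by Seshadri's criterion.
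\end{proof}

\section{Heights and diameters}\label{arith}
In this section $1\le\alpha^3\le2$, the number $\delta>0$ is rational, and constants depend only on $\delta$. We denote by $d(X,\alpha)$ the diameter of the Ricci-flat metric $\omega\in\alpha$. We represent $\alpha$ by a $\Q$-divisor, so that sections are rational functions.

\subsection{The archimedean estimate}
Here Wronskians are trivialized by a $3$-form of norm $1$.

\begin{lemma}\label{arch}
There is a probability measure $\nu$ on $X$, with bounded density, with the following property. Let $\varphi$ be a plurisubharmonic weight on $\alpha$. Let $\Phi_m$ be the supremum of $\log|W|/rm$ over the Wronskians of order $\delta m$ of sections of $m\alpha$ with $|s_a|\le e^{m\varphi}$. Then
\[\limsup_m\int\Phi_m\,d\nu\le\int\varphi\,d\nu+C-c\,d(X,\alpha).\]
\end{lemma}
\begin{proof}
Put $d=2+d(X,\alpha)$ and $k=\lceil8/\delta^3\rceil$. If $d\ge40k$, put $t=d/20k$ and choose $k$ equally spaced points $x_p$ on a diameter. There are smooth functions $0\le\chi_p\le t$ with disjoint supports, with $|d\chi_p|\le2$ and $\chi_p=t$ on $B_p=B(x_p,1)$. If $d<40k$, take $t=0$, $\chi_p=0$ and any points.

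\smallskip\noindent\emph{Charts.}
Each $B_p$ contains a holomorphic chart, defined on the ball of radius $3$ in $\C^3$, in which $\omega$ is comparable to $\rho^2$ times the Euclidean metric, with $\rho\ge d^{-C}$.

Indeed, the volume ratio of $B_p$ is at least $cd^{-6}$. A Ricci-flat ball of radius $s$ with small volume ratio contains a ball of radius at least $cs$ with twice that ratio. Otherwise some collapsed limit would have Hausdorff dimension $6$, contrary to \cite[Theorem 3.1]{CC}. After $C\log d$ steps the ratio is at least $c$. The chart is then given by the density of regular points \cite{CC} and by \cite{An}.

Let $\nu$ be the average of the normalized Lebesgue measures on the unit balls of these $k$ charts. By decreasing approximation, we may assume that $\varphi$ is smooth with positive curvature.

\smallskip\noindent\emph{Cauchy estimates.}
The Green function estimate for non-negative Ricci curvature bounds the $L^1$-oscillation of $\varphi$ in each chart by $d^C$. For a suitable $\rho'=d^{-C'}$, Harnack's inequality then bounds the mean of $\sup_{B(z,\rho')}\varphi-\varphi(z)$ by $1$. Monomials are orthogonal on a polydisk of radius $\rho'/2$ around $z$. Hence the mean of $\Phi_m-\varphi$ on the $p$-th chart is at most
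\begin{equation}\label{cauchy}
C\log d+\sup\frac1{rm}\log\|s_1\wedge\dots\wedge s_r\|_{B_p}+o(1),
\end{equation}
where $\|s\|^2_{B_p}=\int_{B_p}|s|^2e^{-2m\varphi}\omega^3$.

\smallskip\noindent\emph{Few sections concentrate on $B_p$.}
Compare the global $L^2$-norms with weights $\varphi-\chi_p$ and $\varphi$. Write their relative singular values as $e^{m\lambda_a}$; then $\lambda_a\ge0$. Let $\psi$ be the plurisubharmonic envelope of $\varphi-\chi_p$, and normalize Monge-Amp\`ere measures to have mass $1$. By \cite{BB}, the mean of the $\lambda_a$ tends to the difference of the Monge-Amp\`ere energies of $\varphi$ and $\psi$. This difference is at most
\[b_p=\int(\varphi-\psi)\MA(\psi)=\int\chi_p\MA(\psi).\]
Since $\chi_p=t$ on $B_p$ and $r/h^0(m\alpha)\to\delta^3/\alpha^3$, the middle term of \eqref{cauchy} is at most $-t+2b_p/\delta^3+o(1)$.

Put $u=\varphi-\psi\ge0$, and write $\MA(\psi)-\MA(\varphi)=-dd^cu\wedge T$, with $T$ closed, positive and of bounded mass. Then $\int du\wedge d^cu\wedge T\le b_p$. Integration by parts and the Cauchy-Schwarz inequality give
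\[b_p\le\int\chi_p\MA(\varphi)+C\sqrt{b_p}.\]
The supports are disjoint, so $\sum b_p\le2t+Ck$. The average of \eqref{cauchy} over $p$ is therefore at most $C\log d-t/2+C$.
\end{proof}

\subsection{The product formula}
\begin{proposition}\label{diam}
Let $X$, $\alpha$, $Y$ and $P$ be defined over a number field $K$ and satisfy the conclusion of Theorem~\ref{uniform}. For every weak model $\cX$ over $\cO_K$,
\[\frac c{[K:\Q]}\sum_{\sigma\colon K\to\C}d(X^\sigma,\alpha)\le C+\frac\delta4\,h(\cX).\]
\end{proposition}
\begin{proof}
Fix a $3$-form $\Omega\neq0$ over $K$. For each prime $\mathfrak p$, choose a component of the fiber of $\cX$ along which $\Omega$ has least order. It defines an absolute value $|\cdot|_\mathfrak p$ on $K(X)$. Let $\nu_\sigma$ be the measures of Lemma~\ref{arch}. For a finite set $\Sigma\subset H^0(X,m\alpha)$, put
\[\Lambda(\Sigma)=\frac1{m[K:\Q]}\Big(\sum_\mathfrak p\log\max_{s\in\Sigma}|s|_\mathfrak p+\sum_\sigma\int\log\max_{s\in\Sigma}|s|_\sigma\,d\nu_\sigma\Big).\]

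This is bounded below. Indeed, consider the first non-zero Taylor coefficient of a section $s$ at a fixed general algebraic point. At almost all primes it is bounded by $|s|_\mathfrak p$. At the other places it is bounded by $e^{O(m)}|s|_\mathfrak p$ (Izumi's inequality), or by $e^{O(m)}\exp\int\log|s|_\sigma d\nu_\sigma$ (compactness of plurisubharmonic weights). The product formula gives the lower bound.

Call $\Sigma$ \textbf{admissible} if $mP$ is very ample and normally generated, and the span of $\Sigma$ contains $H^0(Y,mP)$. Let $\Lambda_0$ be the infimum of $\Lambda$ on admissible sets.

Let $\Sigma$ be admissible, and $m'$ a large multiple of $m$. Let $\Sigma'\subset H^0(X,rm'\alpha)$ be the set of all $W/\Omega^e$, where $W$ is a Wronskian of order $\delta m'$ of monomials of degree $m'/m$ in $\Sigma$. Divided derivatives in \'etale coordinates on $\cX$ preserve integrality, and $e/rm'=\delta/4$. With Lemma~\ref{arch}, this gives
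\[\Lambda(\Sigma')\le\Lambda(\Sigma)+\frac\delta4h(\cX)+C-\frac c{[K:\Q]}\sum_\sigma d(X^\sigma,\alpha)+o(1).\]
It remains to prove that $\Lambda(\Sigma')\ge\Lambda_0$.

The span of $\Sigma'$ contains all Wronskians of sections of $m'P$. Since $\eps(P,y)>\delta$ everywhere, these have no common zero as sections of $P'=rm'P+eK_Y$. So the section ring of $P'$ is a finite module over the ring they generate. For large $l$, products of monomials in $\Sigma'$ with finitely many fixed sections thus span a space containing $H^0(Y,lP')$. As $K_Y$ is effective and exceptional,
\[H^0(Y,lrm'P)\subset H^0(Y,lP')\subset H^0(X,lrm'\alpha).\]
These products therefore form an admissible set, on which $\Lambda$ is at most $\Lambda(\Sigma')+O(1/l)$.
\end{proof}

\subsection{Specialization}
\begin{lemma}\label{spec}
Every complex Calabi-Yau threefold $X$ is a generic fiber of a family over $\overline\Q$ in which the fibers of height at most $h$ are Zariski dense, for some $h$.
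\end{lemma}
\begin{proof}
Near a general point, present $X$ as a hypersurface $f(z_1,z_2,z_3,y)=0$, where $f-y$ has order at least $2$. Write a $3$-form as $(p/q)\,dz_1dz_2dz_3$, with polynomials satisfying $p(0)=q(0)=1$. The coefficients lie in a finite extension of a field $\Q(t_1,\dots,t_b)$. After scaling the coordinates by an element of $\Z[t_1,\dots,t_b]$, they are integral over this ring.

Specialize the $t_j$ to roots of unity, outside a proper closed subset. The coefficients become algebraic integers with uniformly bounded conjugates. The scheme $\{f=0,\ pq\,\partial_yf\ne0\}$ is a weak model, and our form generates its canonical bundle. Each conjugate contains a graph over a polydisk of fixed radius, on which $|p/q|\ge1/2$. So the norms of the form are bounded below.
\end{proof}

The conclusion of Theorem~\ref{uniform} is an open condition in families. Spread out $(X_i,\alpha_i,Y_i,P_i)$, specialize it to $\overline\Q$ with bounded height, and apply Proposition~\ref{diam}. This gives the following.

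\begin{corollary}\label{cor}
Consider a sparse sequence as in Theorem~\ref{nosparse}. Along a subsequence, a conjugate of $(X_i,\alpha_i)$ under $\Aut(\C)$ specializes, in a smooth polarized family, to a pair with uniformly bounded diameter.
\end{corollary}

\section{Proof of Theorem \ref{nosparse}}
We use the following result.

\begin{theorem}[Dai and Liu \cite{DL}]\label{dl}
Compact K\"ahler manifolds of fixed dimension, with Ricci curvature and volume bounded below and diameter bounded above, fall into finitely many deformation classes.
\end{theorem}

\subsection{Reduction to one threefold}
Suppose that a sparse sequence as in Theorem~\ref{nosparse} exists. Sparseness is invariant under conjugation. By Corollary~\ref{cor} and Theorem~\ref{dl}, we may assume that the $X_i$ are deformation equivalent.

Replace each $X_i$ by a very general small deformation. The class $\alpha_i$ stays ample, and the pseudo-effective cone can only shrink, so the sequence stays sparse. Kuranishi spaces are smooth, and on their very general fibers the ample and pseudo-effective cones are constant under parallel transport (see \cite{Wi}). Passing along overlapping Kuranishi spaces, we may assume that all $X_i$ are equal to one threefold $X$. Non-K\"ahler intermediate fibers cause no difficulty: they are Moishezon \cite{Po}, so their Kuranishi spaces are again smooth, with projective general fiber.

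The classes $\alpha_i$ are unbounded in $\NS(X)\otimes\mathbf R$. Otherwise they would stay in a compact subset of the big cone, contrary to sparseness. By Lemma~\ref{nef}, a limit direction is a nef class $\beta\ne0$ with $c_2(X)\cdot\beta=0$.

Define $s_i$ by $s_i\,\alpha_i^2\cdot\beta=\sqrt{N_i}$. Siu's inequality gives $s_i\beta\le3\sqrt{N_i}\,\alpha_i$, while the volume of $\alpha_i+s_i\beta$ is at least $3\sqrt{N_i}$. Rescale these classes to volume $3/2$ and perturb them to be rational. We get a new sparse sequence on $X$, still denoted by $\alpha_i$, with
\[c_2(X)\cdot\alpha_i\to0.\]

\subsection{The flat limit}
Apply Corollary~\ref{cor} again. We obtain specializations $X_i'$, with Ricci-flat metrics $\omega_i\in\alpha_i$ of bounded diameter. The integral of $|\mathrm{Rm}|^2$ is a fixed multiple of $c_2\cdot\alpha_i$, so it tends to $0$.

A subsequence has a non-collapsed Gromov-Hausdorff limit. The convergence is smooth on the regular set, and the limit metric $\omega$ is flat there. By the $\eps$-regularity theorem of Cheeger, Colding and Tian \cite{CCT}, every iterated tangent cone that splits a line is Euclidean. So all tangent cones are quotients $\C^3/\Gamma$, with $\Gamma$ acting freely on the sphere, and the singular points are finite in number.

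A small annulus of radius $\rho$ around a singular point is close to an annulus in such a cone. There, $\omega$ has a primitive of size $O(\rho)$. Cutting off these primitives gives a closed $2$-form with compact support in the regular set. It equals $\omega$ outside small balls, and its norm is bounded independently of $\rho$. Perturb it slightly so that its class in compactly supported cohomology is rational, and transplant it to $X_i'$.

Thus, for every $\eta>0$, there is an integer $q$ such that, for all large $i$, we have a class $\theta_i\in H^2(X_i',\Q)=\NS(X_i')\otimes\Q$ with the following properties:
\begin{itemize}
\item $q\theta_i$ is integral;
\item $C_0\alpha_i\pm\theta_i$ is ample, where $C_0$ is independent of $\eta$ and $i$;
\item $|\theta_i^p\alpha_i^{3-p}-\alpha_i^3|\le\eta$ for $p=1,2,3$.
\end{itemize}
These properties pass to the generic fiber, hence to $X$.

For nef and big classes $A$ and $\alpha$, let $s$ be the largest number with $s\alpha\le A$. Diskant's inequality \cite[Theorem F]{BFJ} states that
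\[\big((A^2\alpha)^{1/2}-s(\alpha^3)^{1/2}\big)^3\le(A^2\alpha)^{3/2}-A^3(\alpha^3)^{1/2}.\]
Take $A=C_0\alpha_i+\theta_i$. If $\eta$ is small enough, we get $s\ge C_0+1/2$, so $\theta_i$ is big. Hence $q\theta_i$ is a non-zero integral class with $0\le q\theta_i\le qC_0\alpha_i$. This contradicts sparseness for large $i$, and completes the proofs of Theorems \ref{nosparse}, \ref{main}, \ref{cone} and \ref{yau}. \qed

\end{document}
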